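\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sM}{\mathcal M}
\newcommand{\sG}{\mathcal G}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\se}{\mathsf e}
\newcommand{\sP}{\mathsf P}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Power laws for bond percolation in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

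\begin{document}
\maketitle

\begin{abstract}
Critical bond percolation on the square, triangular and hexagonal lattices, homogeneous or not, obeys pure power laws. Up to multiplicative constants, the probability of one arm to distance $n$ is $n^{-5/48}$, and that of $2j$ alternating arms is $n^{-(4j^2-1)/12}$ for every $j\ge1$. The same holds on a broad class of isoradial graphs. For the homogeneous models it follows that $\theta(\pc+\eps)\asymp\eps^{5/36}$ and $\xi(\pc-\eps)\asymp\eps^{-4/3}$. No scaling limit is used. Instead, the star--triangle transformation is made to yield exact formulae on a cylinder, one of which was conjectured by Mitra and Nienhuis.
\end{abstract}

\section{Introduction and results}

\subsection{Overview}

The arm probabilities of critical planar percolation are expected to decay as powers of the distance, with exponents that do not depend on the lattice. Grimmett and Manolescu \cite{GM2} proved a conditional form of this statement for inhomogeneous bond percolation on the square, triangular and hexagonal lattices: if the one-arm exponent, or an alternating-arms exponent, exists for one of these models, then it exists and takes the same value for all of them. They also recorded the belief that the power laws hold up to multiplicative constants, and not merely on the logarithmic scale. The aim of this paper is to prove that stronger statement for these arm events, unconditionally and with explicit exponents.

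The comparison of \cite{GM2}, which rests on the box-crossing property of \cite{GM1}, was extended to isoradial graphs in \cite{GM3} and to random-cluster models in \cite{DLM}. Rotational invariance at large scales was proved in \cite{DKKMO}. A recent preprint of OpenAI \cite{OAI} gives the convergence of square-lattice interfaces to $\mathrm{SLE}_6$; see also the preprint \cite{Zhou1}. By the arguments developed for site percolation on the triangular lattice \cite{LSW,Smi,SW}, such convergence identifies the exponents. However, a scaling limit without a rate leaves an uncontrolled $o(1)$ error at each of about $\log n$ scales, and so determines an arm probability only up to a factor $n^{o(1)}$. It is this factor that we remove. Our proof is independent of \cite{DKKMO,OAI,Zhou1}.

Apart from the integer exponents that follow from box-crossing arguments, we know of two earlier estimates of this precision. For \emph{site} percolation on the triangular lattice, Du, Gao, Li and Zhuang \cite{DGLZ} used a rate of convergence to $\mathrm{SLE}_6$ to obtain sharp asymptotics for half-plane arms and for polychromatic arms in the plane. For bond percolation on the square lattice, the \emph{half-plane} one-arm probability has order $n^{-1/3}$, by the strip formula of Ikhlef and Ponsaing \cite{IP} as completed by Zhou \cite{Zhou2}. As far as we know, the bounds below are new for every bond model, and the one-arm bound in the plane has not been obtained for site percolation either.

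The method is as follows. We cut a short slit in a cylinder, and regard the probability that the interfaces leaving the slit go round the cylinder as a function of the parameters of the rows that meet the slit. The star--triangle transformation imposes enough linear conditions to determine this function. The answer involves Hankel determinants, which may be estimated up to constants.

Several ingredients are borrowed. The exchange of rows and columns is Baxter's \cite{Bax}, and inhomogeneous parameters were used for percolation on a cylinder by Di Francesco and Zinn-Justin \cite{DZ}. Lemma~\ref{lem:feq} is in the spirit of the discrete functional equations of Aufgebauer and Kl\"umper \cite{AK} for spin chains, and Lemma~\ref{lem:braid} uses the Kauffman bracket \cite{Kau}. The formula that governs the one-arm event was conjectured by Mitra and Nienhuis \cite{MN}.

The models and exponents are introduced in Sections~\ref{sec:models} and~\ref{sec:exp}, and the results are stated in Section~\ref{sec:res}. Section~\ref{sec:stt} develops the star--triangle transformation on a cylinder, and Section~\ref{sec:proofs} contains the proofs of the theorems.

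\subsection{The models}\label{sec:models}

In bond percolation on a planar graph, the edges $e$ are independently \emph{open} with given probabilities $p_e$, and a dual edge is \emph{open$^*$} when the edge that it crosses is not open. We write $\lra$ for connection by an open path, and $C_0$ for the open cluster at the origin.

On the square, triangular and hexagonal lattices, let $p_e\in(0,1)$ depend only on the direction of $e$. The critical surface is $p_0+p_1=1$ for the square lattice, and $p_0+p_1+p_2-p_0p_1p_2=1$ for the triangular lattice. For the hexagonal lattice, replace each $p_r$ by $1-p_r$ in the latter equation. Let $\sM$ be the set of these critical models.

A planar graph is \emph{isoradial} if every face is inscribed in a circle of radius $1$ whose centre lies in the face. If $e$ subtends the angle $\vartheta_e$ at such a centre, the \emph{canonical} measure is given by
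\[
\frac{p_e}{1-p_e}=\frac{\sin\frac13(\pi-\vartheta_e)}{\sin\frac13\vartheta_e}.
\]
Let $\sG$ be the class of canonical models on isoradial graphs with the bounded-angles and square-grid properties of \cite{GM3}. It includes all periodic isoradial graphs. Each member of $\sM$ has an isoradial embedding for which it is canonical, and in this way $\sM\subseteq\sG$.

\subsection{Critical exponents}\label{sec:exp}

We write $f\asymp g$ if $f/g$ is bounded away from $0$ and $\infty$ in the limit under consideration, and $f\sim g$ if $f/g\to1$. Let $B_n=[-n,n]^2$. Let $A_1(N,n)$ be the event that an open path joins $\partial B_N$ to $\partial B_n$. Let $A_{2j}(N,n)$ be the event that the annulus between these boundaries is crossed by $2j$ disjoint paths which, in cyclic order, are alternately open and open$^*$. We refer to `open' and `open$^*$' as the two \emph{colours}.

The arm exponent $\rho_k$ exists, in the usual logarithmic sense, if $\PP[A_k(N,n)]=n^{-\rho_k+o(1)}$ for fixed large $N$. The other exponents at criticality are defined in the same sense by
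\[
\PP(0\lra\partial B_n)=n^{-1/\rho+o(1)},\quad
\PP(0\lra x)=|x|^{-\eta+o(1)},\quad
\PP(|C_0|\ge n)=n^{-1/\delta+o(1)}.
\]
Note that we define $\rho$ and $\delta$ through tail probabilities.

For a homogeneous model with edge-parameter $p$, let $\theta(p)=\PP_p(|C_0|=\infty)$ and $\chi_k(p)=\EE_p(|C_0|^k;\,|C_0|<\infty)$. For $p<\pc$, the correlation length is given by $1/\xi(p)=-\lim_n n^{-1}\log\PP_p(0\lra\partial B_n)$. The near-critical exponents $\beta$, $\nu$, $\gamma$, $\Delta$ are those of $\theta$, $1/\xi$, $1/\chi_1$, $\chi_k/\chi_{k+1}$, respectively, as powers of $|p-\pc|$.

\subsection{Principal results}\label{sec:res}

\begin{theorem}\label{thm:main}
Let $\rho_1=\frac5{48}$, and $\rho_{2j}=\frac1{12}(4j^2-1)$ for $j\ge1$. For every model in $\sG$, and in particular every model in $\sM$, and for every $k\in\{1,2,4,6,\dots\}$, there exist $c,C,N_0\in(0,\infty)$ such that
\[
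c\Bigl(\frac Nn\Bigr)^{\rho_k}\le\PP[A_k(N,n)]\le C\Bigl(\frac Nn\Bigr)^{\rho_k},\qquad n\ge2N\ge2N_0.
\]
\end{theorem}

The remaining exponents at criticality follow with the same precision.

\begin{cor}\label{cor:crit}
For every model in $\sM$,
\[
\PP(0\lra\partial B_n)\asymp n^{-5/48},\qquad
\PP(0\lra x)\asymp|x|^{-5/24},\qquad
\PP(|C_0|\ge n)\asymp n^{-5/91}.
\]
\end{cor}

Kesten's scaling relations lose only constant factors. They therefore convert the cases $k=1,4$ of Theorem~\ref{thm:main} into the following.

\begin{theorem}\label{thm:near}
For homogeneous bond percolation on the square, triangular or hexagonal lattice, and $k\ge1$, we have as $\eps\downarrow0$ that
\[
\theta(\pc+\eps)\asymp\eps^{5/36},\qquad
\xi(\pc-\eps)\asymp\eps^{-4/3},\qquad
\chi_k(\pc\pm\eps)\asymp\eps^{-(91k-5)/36}.
\]
\end{theorem}

The one-arm estimate comes from the case $\phi=\pi/2$ of the next theorem. The cylinder and its loops are described at the start of Section~\ref{sec:stt}.

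\begin{theorem}\label{thm:MN}
On the cylinder of even circumference $L$, let $K$ be the number of contractible loops that surround the origin. Then
\[
\EE_L\bigl[(2\cos\phi)^K\bigr]=\frac{d_L(\phi)}{d_L(\pi/3)},\qquad
d_L(\phi)=e^{-iL\phi/2}\det\Bigl[\binom{k+l}{k}+e^{i\phi}1_{\{k=l\}}\Bigr]_{0\le k,l<L}.
\]
For fixed $\phi\in[0,2\pi/3)$, this quantity is $\asymp L^{\frac1{12}-\frac{3\phi^2}{4\pi^2}}$.
\end{theorem}

As noted in \cite{MN}, $d_L(\pi/3)$ is the square of the number of half-turn symmetric alternating sign matrices of order $L$. The identity above is thus the conjecture of \cite{MN} for even $L$, and the exponent is the one predicted there by Coulomb gas methods.

Our method sees only events that are determined by the connections of interfaces. It says nothing about non-alternating colour sequences. Nor do we prove that $n^{\rho_k}\PP[A_k(N,n)]$ converges. As in \cite{GM2}, the near-critical statement is confined to homogeneous models because of the symmetry assumed in \cite{Kes}.

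\section{Star--triangle transformation}\label{sec:stt}

\subsection{Loops on a cylinder}

Let $L\ge2$ be even, and identify $\RR^2$ with $\CC$. The cylinder $\CC/L\ZZ$ is divided into \emph{tiles} $[r-1,r]\times[k-1,k]$, indexed by the \emph{column} $r\in\{1,\dots,L\}$ and the \emph{row} $k\in\ZZ$. Write N, E, S, W for the midpoints of the sides of a tile. A tile of \emph{type $a$} carries the quarter-circles WN and SE, and a tile of \emph{type $b$} carries WS and NE.

Call a point $(x,y)\in\ZZ^2$ primal if $x+y$ is even, and dual otherwise. Exactly one diagonal of each tile avoids the two quarter-circles. We declare it open if it is primal, and open$^*$ if it is dual. Let $\PP_L$ be the measure under which the types are independent and uniform. This is critical bond percolation on a square lattice wrapped diagonally round the cylinder, and the quarter-circles form its interfaces.

A row in which the types alternate is a \emph{barrier}. Its diagonals form a circuit round the cylinder, which no interface crosses. Barriers occur infinitely often in both directions, so the interfaces are almost surely closed \emph{loops}. Let $K$ be as in Theorem~\ref{thm:MN}, and put
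\[
F(\phi)=\EE_L\bigl[(2\cos\phi)^K\bigr].
\]
A loop that surrounds the origin passes through at least two of the $L$ midpoints at height $0$, whence $K\le L/2$.

Fix $j\ge1$. A \emph{hole} is a vertical translate, by an integer, of one of the sets
\[
S=\{0\}\times[0,j],\qquad S'=[0,1]\times[0,j-1].
\]
We remove the interior of the hole or, if it is a segment, cut the cylinder along it. The new boundary comprises $2j$ sides of tiles, whose midpoints are called \emph{legs}. The curves outside the hole join the legs in pairs by $j$ \emph{arcs}. For a hole $T$, let $E(T)$ be the event that every arc becomes a non-contractible closed curve when $T$ is shrunk to a point. We write $E_j=E(S)$.

When $j=1$, the hole is one side of a tile, and $E(T)$ is the event that the loop through its midpoint is non-contractible. On this event, lift the loop to a curve $\ell:\RR\to\CC$ with $\ell(t+1)=\ell(t)+L$. The function $\ell(t)-\ell(t')$ does not vanish on $\{t>t'\}$, and so has a unique continuous argument that equals $0$ when $t=t'+1$. The limit $t\downarrow t'$ gives a real-valued determination of the direction of the tangent, which varies continuously along the loop and under smooth isotopies. Let $W(T)$ be its value at the midpoint of $T$. For $\alpha\in\RR$, set
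\[
X(T)=\begin{cases}1_{E(T)}\,e^{i\alpha W(T)/\pi}&\text{if }j=1,\\ 1_{E(T)}&\text{if }j\ge2.\end{cases}
\]
\emph{We take $\alpha=0$ whenever $j\ge2$.} The variable $X(T)$ is unchanged by isotopies that fix a neighbourhood of the hole, and by the deletion of loops that avoid the hole.

\subsection{Exchange of rows and columns}

Give column $r$ a real parameter $u_r$ with $|u_r|<\pi/6$. Give row $k$ a complex parameter $v_k$ with $|\Re v_k|<\pi/3$, where $v_k=0$ for all but finitely many $k$. The two types of tile $(r,k)$ receive the weights $a(v_k-u_r)$ and $b(v_k-u_r)$, where
\begin{equation}\label{eq:weights}
a(t)=\frac{\sin(\frac\pi6+t)}{\cos t}=\frac{1+\sqrt3\tan t}{2},\qquad
b(t)=\frac{\sin(\frac\pi6-t)}{\cos t}=1-a(t).
\end{equation}
These weights are probabilities in all but finitely many rows. Their product is therefore a complex measure of mass $1$ and finite total variation, and we refer to integrals against it as \emph{means}. It equals $\PP_L$ when all parameters vanish.

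We have $|X(T)|\le1$, and $X(T)$ is determined by the tiles between the nearest barriers above and below $T$. A row with parameter $0$ is a barrier with probability bounded away from $0$, locally uniformly in $u=(u_r)$. This has two consequences. First, the mean of $X(T)$ is jointly continuous in the parameters. Second, two product measures of this kind, of mass $1$ and bounded total variation, that agree between heights $-m$ and $m$ give means that differ by $O(e^{-cm})$. We call the second fact \emph{screening}.

We use the star--triangle transformation in its loop form. Consider strands running side by side, and let $\se_r$ be the diagram in which strands $r$ and $r+1$ are cut and joined to one another on each side of the cut. Up to isotopy and deletion of loops, $\se_r^2=\se_r$ and $\se_r\se_{r\pm1}\se_r=\se_r$. The formal combinations
\[
R_r(y)=\frac{\sin(\frac\pi3-y)\,\mathbf 1+\sin y\;\se_r}{\sin(\frac\pi3+y)}
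\]
have coefficients with sum $1$. By the relations above they satisfy (see \cite{Bax,DZ})
\begin{equation}\label{eq:YB}
R_1(y)R_2(y+y')R_1(y')=R_2(y')R_1(y+y')R_2(y),\qquad R_r(y)R_r(-y)=\mathbf 1.
\end{equation}

View rows and columns as \emph{tracks}, oriented rightwards and upwards, and labelled $v_k-\pi/6$ and $u_r$ respectively. Read from south-west to north-east, tile $(r,k)$ is $R(u_r-v_k+\pi/6)$. The argument is the label of the track entering from the right minus that of the track entering from the left. Two adjacent parallel tracks may be made to cross at an \emph{extra tile}, weighted by the same rule. The first identity of \eqref{eq:YB} moves the extra tile past a transverse track. It is an identity between diagrams in a disc, and so preserves the mean of $X(T)$ whenever the disc lies outside the hole.

\begin{lemma}\label{lem:sym}
\textup{(a)} The mean of $X(T)$ does not depend on the parameters of the rows above or below $T$.

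\textup{(b)} The mean $f_u(v_1,\dots,v_j)$ of $X(S)$ is symmetric in $v_1,\dots,v_j$.

\textup{(c)} It is also symmetric in $u_1,\dots,u_L$.
\end{lemma}

\begin{proof}
(a) Take the highest row above $T$ whose parameter $v$ is non-zero. Insert $R(v)R(-v)$ between it and the next row up, carry one of the two extra tiles round the cylinder, and cancel it against the other. The two rows have been exchanged. Repeating this sends the parameter $v$ to infinity, so by screening it may be replaced by $0$. The other rows above and below $T$ are treated in turn.

(b) Insert an extra tile between rows $k$ and $k+1$, immediately to the right of $S$. Its term $\se$ joins two adjacent legs by a contractible arc, and contributes nothing. The insertion therefore multiplies the mean by the coefficient of $\mathbf 1$. Now carry the tile through all $L$ columns. This exchanges $v_k$ and $v_{k+1}$, and leaves the tile immediately to the left of $S$, where it acts as the same scalar. The scalar is finite and non-zero unless $v_k-v_{k+1}=\pm\pi/3$, and that case follows by continuity.

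(c) Let $1\le r<L$, and let columns $r$ and $r+1$ cross at an extra tile at height $m$. Since $S$ does not lie between them, the mean does not depend on $m$. Let $m\to\pm\infty$ and use screening.
\end{proof}

\subsection{Special values of the row parameters}

Write $f=f_0$ for the mean when all $u_r$ vanish. The next two lemmas will determine both $f$ and $F$.

\begin{lemma}\label{lem:feq}
Fix $v_1,\dots,v_{j-1}$, and let $g(v)=f(v_1,\dots,v_{j-1},v)\prod_{k<j}\sin(v-v_k)$. Then
\begin{equation}\label{eq:feq}
e^{i\alpha/2}g(v+\tfrac\pi6)+(-1)^je^{-i\alpha/2}g(v-\tfrac\pi6)=O(v^L)\qquad\text{as }v\to0.
\end{equation}
\end{lemma}

\begin{proof}
We work first with general $u$. Let $h$ be the mean of $X(S')$ when rows $1,\dots,j-1$ have parameters $v_1,\dots,v_{j-1}$, and put $t_k=v_k-u_1$. We claim that
\begin{align}
f_u(v_1,\dots,v_{j-1},u_1-\tfrac\pi6)&=e^{i\alpha/2}\,h\prod_{k<j}b(t_k),\label{eq:deg1}\\
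f_u(u_1+\tfrac\pi6,v_1,\dots,v_{j-1})&=e^{-i\alpha/2}\,h\prod_{k<j}a(t_k).\label{eq:deg2}
\end{align}

In \eqref{eq:deg1}, tile $(1,j)$ has type $b$ with weight $1$. If $1\le k<j$, and tile $(1,k+1)$ has type $b$ while tile $(1,k)$ has type $a$, then two adjacent legs of $S$ are joined by a contractible arc. Hence, on $E(S)$, all the tiles $(1,1),\dots,(1,j)$ have type $b$. Suppose that they do. The right legs of $S$ then lead through these tiles to the bottom leg and the $j-1$ right legs of $S'$. The top leg of $S'$ leads through tile $(1,j)$ to the highest left leg of $S$. The other left legs of the two holes coincide. The two systems of arcs thus differ only by short pieces in the first column, and $E(S)$ occurs if and only if $E(S')$ does. When $j=1$, the quarter-circle WS between the two midpoints gives $W(S)=W(S')+\pi/2$. Finally, $X(S')$ does not depend on the tiles inside $S'$, and its mean is $h$ by Lemma~\ref{lem:sym}(a). This proves \eqref{eq:deg1}.

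The proof of \eqref{eq:deg2} is the mirror image in a horizontal line. Tile $(1,1)$ has type $a$, which forces the same of the $j-1$ tiles above it. The relevant hole is $S'+i$, and $W(S)=W(S'+i)-\pi/2$ when $j=1$.

Define $g_u$ from $f_u$ as in the statement. By Lemma~\ref{lem:sym}(b) and the two identities,
\[
e^{i\alpha/2}g_u(u_1+\tfrac\pi6)
=h\prod_{k<j}\frac{\sin(\frac\pi6+t_k)\sin(\frac\pi6-t_k)}{\cos t_k}
=(-1)^{j-1}e^{-i\alpha/2}g_u(u_1-\tfrac\pi6).
\]
So the left side of \eqref{eq:feq}, with $g_u$ in place of $g$, vanishes at $v=u_1$. By Lemma~\ref{lem:sym}(c), it vanishes at every $u_r$. It is analytic for $|\Re v|<\pi/6$, and converges locally uniformly as $u\to0$. Let $u\to0$ through vectors with distinct entries, and apply Hurwitz's theorem.
\end{proof}

\begin{lemma}\label{lem:braid}
If $\Im v_1,\dots,\Im v_j$ all tend to $\pm\infty$ \textup(with the same sign\textup), then $f(v_1,\dots,v_j)\to F(\alpha\mp2\pi j/3)$.
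\end{lemma}

\begin{proof}
By \eqref{eq:weights}, the weights in rows $1,\dots,j$ converge to $a=\zeta$ and $b=\zeta^{-1}$, where $\zeta=e^{\pm i\pi/3}$. Draw each tile of these rows as a horizontal strand passing over a vertical strand. Such a crossing stands for the sum of its two resolutions, with weight $\zeta$ when the upper strand turns left and $\zeta^{-1}$ when it turns right. This is the rule of the Kauffman bracket. Since $\zeta^2+\zeta^{-2}+1=0$,
\[
(\zeta\mathbf 1+\zeta^{-1}\se)(\zeta^{-1}\mathbf 1+\zeta\se)=\mathbf 1.
\]
That is, the weighted sum of $X(S)$ over resolutions is unchanged when a lower strand slides beneath an upper strand so as to create or remove two crossings.

Condition on all other rows. The diagram has two layers, neither of which crosses itself. The upper layer consists of $j$ horizontal arcs going round the cylinder from $S$ to $S$. The lower layer consists of disjoint loops that avoid $S$, of which we keep the finitely many that meet rows $1,\dots,j$. Collapsing these rows shrinks $S$ to the origin and turns the lower layer into a sample of $\PP_L$. The number of its contractible loops that surround $S$ therefore has the law of $K$.

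By the invariance just noted, we may apply to the lower layer alone any isotopy of the cut cylinder. This surface is a sphere with three holes, in which every simple loop either bounds a disc or is parallel to one of the three holes. We may thus move the loops that surround $S$ to small concentric ovals about $S$, and move all other loops off the upper layer, whereupon they may be deleted.

The innermost oval has $2j$ crossings with the strands that leave $S$. Unless these strands all turn left or all turn right, two adjacent ones turn towards each other and form a contractible arc, so that $X(S)=0$. If all turn left, the weight is $\zeta^{2j}$, and the effect is to remove the oval and rotate the hole clockwise through one leg. This does not affect $E(S)$, and it lowers $W(S)$ by $\pi$ when $j=1$. If all turn right, the weight and the rotation are reversed. The oval may therefore be removed in exchange for the factor
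\[
\zeta^{2j}e^{-i\alpha}+\zeta^{-2j}e^{i\alpha}=2\cos(\alpha\mp2\pi j/3).
\]
After all ovals are removed, only the horizontal arcs remain, and $X(S)=1$. Now take the expectation.
\end{proof}

\section{Power laws for arm probabilities}\label{sec:proofs}

Throughout this section, $L\to\infty$ through even values, and constants may depend on $j$ and $\phi$.

\subsection{The arm events and their determinants}

Let $\pi_k(N,n)$ be the probability of $A_k(N,n)$ when the whole plane is tiled as in Section~\ref{sec:stt}, with independent uniform types. This is the critical homogeneous square-lattice model, and it belongs to $\sG$. We use two known facts, each valid for $k\in\{1,2,4,\dots\}$ and sufficiently large $N_0$. The first is the comparison theorem of Grimmett and Manolescu \cite[Section~8]{GM3} (see also \cite{GM2} for $\sM$, and \cite[Theorem~1.4]{DLM} for periodic graphs): for each model in $\sG$,
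\begin{equation}\label{eq:GM}
\PP[A_k(N,n)]\asymp\pi_k(N,n),\qquad\text{uniformly in }n\ge2N\ge2N_0.
\end{equation}
The second is quasi-multiplicativity \cite{Kes,Nol}:
\begin{equation}\label{eq:QM}
\pi_k(N_0,n)\asymp\pi_k(N_0,N)\,\pi_k(N,n),\qquad\text{uniformly in }n\ge2N\ge4N_0.
\end{equation}

For an exponentially decaying function $w:\RR\to\CC$, let
\[
H[w]=\det\Bigl[\int_\RR s^{k+l}w(s)\,ds\Bigr]_{0\le k,l<L}.
\]
This is unchanged if the monomials are replaced by other monic polynomials of the same degrees, and in particular if $s^{k+l}$ is replaced by $(s+s_0)^{k+l}$ with $s_0\in\CC$. Put
\[
w_*(s)=\frac1{2\cosh(\pi s/3)},\qquad
D(\phi)=H\Bigl[\frac{\cosh(\pi s/6+i\phi/2)}{\cosh(\pi s/2)}\Bigr].
\]
For given $j\ge1$, let $J=\{1-j,3-j,\dots,j-1\}$, a set of size $j$, and define
\[
\kappa(s)=\tfrac12\bigl(e^{\pi s/2}+(-1)^je^{-\pi s/2}\bigr),\qquad
\Pi(s)=\prod_{m\in J}(s-im),\qquad Q(s)=\frac{\kappa(s)}{\Pi(s)}.
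\]
The function $Q$ is entire and even. It has no zeros in the strip $|\Im s|<j+1$, and is positive on the real and imaginary axes within that strip. Finally, let
\begin{equation}\label{eq:wj}
w_j(s)=3^{-j}\,\frac{Q(s/3)}{Q(s)}=\frac{\kappa(s/3)}{\kappa(s)}\prod_{m\in J,\ m>0}\frac{s^2+m^2}{s^2+9m^2}.
\end{equation}

Theorem~\ref{thm:main} follows from three propositions, whose proofs occupy Sections~\ref{sec:exact}--\ref{sec:sep}.

\begin{prop}\label{prop:exact}
\textup{(a)} For all even $L$ and real $\phi$, we have $F(\phi)=D(\phi)/D(\pi/3)$. This is non-zero for $|\phi|<\pi$.

\textup{(b)} For $j\ge1$,
\[
\PP_L(E_j)\sim\frac{H[w_j]}{D(\pi/3)}\prod_{m\in J}\frac{Q(im/3)}{Q(im)}.
\]
\end{prop}

\begin{prop}\label{prop:asym}
For $0\le\phi<2\pi/3$ and $j\ge1$,
\[
|D(\phi)|\asymp H[w_*]\,L^{\frac7{36}-\frac{3\phi^2}{4\pi^2}},\qquad
H[w_j]\asymp H[w_*]\,L^{\frac7{36}-\frac{j^2}3}.
\]
\end{prop}

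\begin{prop}\label{prop:plane}
For $j\ge1$ and any sufficiently large fixed $N$, we have as $n\to\infty$ that
\[
\PP_{8n}(K=0)\asymp\pi_1(N,n),\qquad \PP_{8n}(E_j)\asymp\pi_{2j}(N,n).
\]
\end{prop}

\subsection{Proofs of the principal results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:exact} and~\ref{prop:asym},
\[
\PP_L(K=0)=F(\pi/2)\asymp L^{\frac1{12}-\frac3{16}}=L^{-\rho_1},\qquad
\PP_L(E_j)\asymp L^{\frac1{12}-\frac{j^2}3}=L^{-\rho_{2j}}.
\]
Proposition~\ref{prop:plane} gives $\pi_k(N_0,n)\asymp n^{-\rho_k}$ for fixed large $N_0$. The claim follows by \eqref{eq:QM} and \eqref{eq:GM}, after doubling $N_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
We follow the standard route of \cite{Kes0}, using the box-crossing property of \cite{GM1}. The first relation follows from Theorem~\ref{thm:main} by the FKG inequality, on opening every edge that meets $B_{N_0}$. If $0\lra x$, there are arms from $0$ and $x$ across disjoint boxes of size comparable to $|x|$. Conversely, two such arms may be joined by a bounded number of box-crossings. This gives the second relation.

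By Markov's inequality,
\[
\PP\bigl(|C_0|\ge n^{2-\rho_1}\bigr)\le\PP(0\lra\partial B_n)+n^{\rho_1-2}\sum_{x\in B_n}\PP(0\lra x)\le Cn^{-\rho_1}.
\]
For vertices $x,y\in B_{2n}\setminus B_n$, independence in disjoint annuli and Theorem~\ref{thm:main} give $\PP(x,y\in C_0)\le Cn^{-2\rho_1}(1+|x-y|)^{-\rho_1}$. Conditional on $0\lra\partial B_n$, the number of vertices of $C_0$ in $B_{2n}\setminus B_n$ therefore has mean $\asymp n^{2-\rho_1}$ and second moment $O(n^{4-2\rho_1})$. By the Paley--Zygmund inequality, $\PP(|C_0|\ge cn^{2-\rho_1})\ge cn^{-\rho_1}$. It remains to note that $\rho_1/(2-\rho_1)=5/91$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Kesten's theorems \cite{Kes} (see also \cite[Section~7]{Nol}) apply to these three models, as observed in \cite[Section~1.4]{GM2}. They provide a length $\Lambda=\Lambda(p)$ such that, as $p\to\pc$,
\[
|p-\pc|\,\Lambda^2\,\PP_{\pc}[A_4(N_0,\Lambda)]\asymp1,\qquad
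\chi_k(p)\asymp\Lambda^{2k}\,\PP_{\pc}(0\lra\partial B_\Lambda)^{k+1},
\]
together with $\theta(p)\asymp\PP_{\pc}(0\lra\partial B_\Lambda)$ for $p>\pc$, and $\xi(p)\asymp\Lambda$ for $p<\pc$. Since $\rho_4=5/4$, the first relation gives $\Lambda\asymp|p-\pc|^{-4/3}$. Substitute this into the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MN}]
By Proposition~\ref{prop:exact}(a) and continuity, $F>0$ on $[0,\pi)$. Its order of magnitude is then given by Proposition~\ref{prop:asym}. It remains to show that $D/d_L$ does not depend on $\phi$. We use the classical integral
\begin{equation}\label{eq:sec}
\int_\RR\frac{e^{ts}}{2\cosh(\pi s/2)}\,ds=\frac1{\cos t},\qquad|\Re t|<\frac\pi2.
\end{equation}
For small $t$, put $z=\sin t/\sin(\frac\pi3-t)$, and define polynomials $q_k$ of degree $k$ by $\sum_kq_k(s)z^k=\sin(\frac\pi3-t)e^{ts}$. With $t',z'$ related in the same way,
\[
\sum_{k,l}z^kz'^{\,l}\int_\RR\frac{q_k(s)q_l(s)e^{\pm\pi s/6}}{2\cosh(\pi s/2)}\,ds
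=\frac{\sin(\frac\pi3-t)\sin(\frac\pi3-t')}{\sin(\frac\pi3\mp(t+t'))}.
\]
The right side equals $\frac{\sqrt3}2(1-zz')^{-1}$ for the upper sign, and $\frac{\sqrt3}2(1+z+z')^{-1}$ for the lower. In the basis $(q_k)$, the matrix defining $D(\phi)$ is therefore $\frac{\sqrt3}2\bigl[e^{i\phi/2}1_{\{k=l\}}+e^{-i\phi/2}(-1)^{k+l}\binom{k+l}k\bigr]$, whose determinant is $(\sqrt3/2)^Ld_L(\phi)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exact}}\label{sec:exact}

We begin with two preliminaries. First, $D$ is even, and with $z=e^{i\phi}$ we have $D(\phi)=z^{-L/2}\det(zG_++G_-)$, where $G_\pm$ are the moment matrices of the positive weights $e^{\pm\pi s/6}/(2\cosh(\pi s/2))$. These matrices are positive definite. Hence
\begin{equation}\label{eq:roots}
z^{L/2}D\text{ is a polynomial in $z$ of degree exactly $L$, with all roots in }(-\infty,0).
\end{equation}

Second, let $\sU$ be the span of the $L+j$ functions $e^{imv}/\cos^Lv$ with $|m|\le L+j-1$ and $m\equiv j-1\pmod2$. On summing over the types in rows $1,\dots,j$, we see from \eqref{eq:weights} that the function $g$ of Lemma~\ref{lem:feq} lies in $\sU$. Introduce the linear functionals
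\[
I_l(\psi)=\int_{\RR+ij}\frac{s^l\psi(s)}{\kappa(s)}\,ds\quad(0\le l<L),\qquad
\delta_m(\psi)=\psi(im)\quad(m\in J).
\]
They will be applied only to analytic functions $\psi$ of $s$ for which the integrand decays exponentially in horizontal strips, so that contours may be moved. For real $t$,
\begin{equation}\label{eq:shift}
\kappa(t+ij)=i^j\cosh\frac{\pi t}2,\qquad
\kappa\Bigl(\frac{t+ij}3\Bigr)=i^j\cosh\Bigl(\frac{\pi t}6-\frac{i\pi j}3\Bigr).
\end{equation}
By \eqref{eq:sec}, $I_l(e^{vs})$ is the $l$th derivative of $2i^{-j}e^{ijv}/\cos v$. This function lies in $\sU$, has a pole of order exactly $l+1$ at $\pi/2$, and is $O(e^{-(j+1)\Im v})$ as $\Im v\to\infty$. These $L$ functions, together with $\delta_m(e^{vs})=e^{imv}$ for $m\in J$, thus form a basis of $\sU$. In other words, every $g\in\sU$ may be written uniquely as $g(v)=\sigma(e^{vs})$, with $\sigma$ a linear combination of the $I_l$ and $\delta_m$. In this representation, \eqref{eq:feq} reads
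\begin{equation}\label{eq:orth}
\sigma\Bigl(s^k\kappa\Bigl(\frac s3+\frac{i\alpha}\pi\Bigr)\Bigr)=0,\qquad0\le k<L.
\end{equation}

\begin{proof}[Proof of part \textup{(a)}]
Take $j=1$, so that $g=f$ and $\kappa(s)=\sinh(\pi s/2)$. There are a polynomial $q$ of degree less than $L$ and numbers $f_\pm$ such that, for each choice of sign,
\[
\sigma(\psi)=\int_{\RR\pm i}\frac{q(s)\psi(s)}{\sinh(\pi s/2)}\,ds+f_\pm\,\psi(0).
\]
The upper sign is the representation above. The lower is obtained by moving the contour across the simple pole at $0$. With $\psi=e^{vs}$, the integral tends to $0$ as $\Im v\to\pm\infty$. Hence $f_\pm=F(\alpha\mp2\pi/3)$ by Lemma~\ref{lem:braid}.

Let $\mathbf q$ be the vector of coefficients of $q$, and let
\[
M_\pm=\Bigl[\int_{\RR\pm i}s^{k+l}\,\frac{\sinh(\pi s/6+i\alpha/2)}{\sinh(\pi s/2)}\,ds\Bigr]_{0\le k,l<L}.
\]
The substitution $s=t\pm i$ shows that $\det M_\pm=D(\alpha\mp2\pi/3)$. Equation \eqref{eq:orth} states that
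\[
M_\pm\mathbf q=-i\sin(\alpha/2)\,f_\pm\,(1,0,\dots,0)^{\mathsf T}.
\]
When $k+l\ge1$, the integrand has no pole at $0$, and both contours may be moved to $\RR$. The $(0,0)$ cofactors of $M_+$ and $M_-$ therefore have a common value $m(\alpha)$. By Cramer's rule,
\[
q(0)\det M_\pm=-i\sin(\alpha/2)\,m(\alpha)\,f_\pm.
\]
Now $m(\alpha)$ is analytic in $\alpha$, and $m(0)>0$ because it is a Gram determinant for a positive weight. It follows that
\begin{equation}\label{eq:period}
F(\alpha-\tfrac{2\pi}3)\,D(\alpha+\tfrac{2\pi}3)=F(\alpha+\tfrac{2\pi}3)\,D(\alpha-\tfrac{2\pi}3)
\end{equation}
outside a discrete set of real $\alpha$, and hence for all real $\alpha$.

Since $K\le L/2$, the function $z^{L/2}F$ is a polynomial in $z=e^{i\phi}$ of degree at most $L$. By \eqref{eq:roots}, $F/D$ is a rational function of $z$ whose poles on the Riemann sphere all lie in $(-\infty,0)$. By \eqref{eq:period}, it is invariant under $z\mapsto e^{4\pi i/3}z$. It therefore has no poles, and is constant. The constant is fixed by $F(\pi/3)=1$, and the last assertion of (a) follows from \eqref{eq:roots}.
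\end{proof}

Part (b) requires a lemma on polynomial approximation, which is proved in Section~\ref{sec:op}.

\begin{lemma}\label{lem:approx}
Let $w$ be a weight with $cw_*\le w\le Cw_*$, where $c>0$. Let $S_n$ be the orthogonal projection of $L^2(w)$ onto the polynomials of degree less than $n$. Suppose that $\chi$ is analytic in a strip $|\Im s|<d$, and is $O(1/|s|)$ at infinity in every narrower strip. Then $S_n\chi(s)\to\chi(s)$ whenever $|\Im s|<d$.
\end{lemma}

\begin{proof}[Proof of part \textup{(b)}]
Take $\alpha=0$. In the $j\times j$ determinants below, $m$ runs through $J$, and the exponent $k$ through $0,\dots,j-1$.

\emph{Step 1: an exact formula.} Let $\sV$ be the space of all $g\in\sU$ that satisfy \eqref{eq:feq}. By \eqref{eq:shift} and \eqref{eq:roots},
\begin{equation}\label{eq:block}
\det\bigl[I_l(s^k\kappa(s/3))\bigr]_{0\le k,l<L}=D(2\pi j/3)\ne0.
\end{equation}
So for each $m\in J$ there is a unique solution $\sigma_m$ of \eqref{eq:orth} of the form $\delta_m+\sum_lc_lI_l$. The functions $g_m(v)=\sigma_m(e^{vs})$ form a basis of $\sV$, and $e^{-imv}g_m(v)\to1$ as $\Im v\to\infty$.

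We have $\det[e^{imv_r}]_{m,r}=\prod_{r<r'}2i\sin(v_{r'}-v_r)$. By Lemmas~\ref{lem:sym}(b) and~\ref{lem:feq}, the product $f\cdot\det[e^{imv_r}]$ is antisymmetric, and lies in $\sV$ as a function of each of its $j$ variables. Since $\dim\sV=j$, it is a constant multiple of $\det[g_m(v_r)]$. To find the constant, add $it$ to each $v_r$ and let $t\to\infty$. As $\sum_{m\in J}m=0$, the first determinant is unchanged and the second converges to it. By Lemma~\ref{lem:braid},
\[
f(v_1,\dots,v_j)=F(2\pi j/3)\,\frac{\det[g_m(v_r)]}{\det[e^{imv_r}]}.
\]
Letting all $v_r$ tend to $0$, we obtain
\begin{equation}\label{eq:Ej}
\PP_L(E_j)=F(2\pi j/3)\,\frac{\det[\sigma_m(s^k)]}{\det[(im)^k]}.
\end{equation}
(For $L=2$ and $j=1,2,3$ this gives $\frac12$, $\frac{11}{64}$, $\frac7{128}$, in agreement with direct enumeration.)

\emph{Step 2: a determinant that can be evaluated.} Consider the square matrix of order $L+j$ whose rows are the functionals $I_l$, $\delta_m$, applied to the columns
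\[
s^k\kappa(s/3)=s^k\Pi(s/3)Q(s/3)\quad(0\le k<L),\qquad s^kQ(s/3)\quad(0\le k<j).
\]
We compute its determinant in two ways. Row operations replace $\delta_m$ by $\sigma_m$, which vanishes on the first $L$ columns. The matrix becomes block triangular, with \eqref{eq:block} as the determinant of its first block.

Alternatively, note that the columns are $Q(s/3)$ times polynomials, one of each degree less than $L+j$. Column operations therefore replace $s^k\Pi(s/3)$ by $3^{-j}s^k\Pi(s)$, which has the same leading term. The $\delta_m$ vanish on these $L$ new columns. The first block now has entries $\int_{\RR+ij}s^{k+l}w_j(s)\,ds$, and the contour may be moved to $\RR$. Equating the two results,
\begin{equation}\label{eq:two}
D(2\pi j/3)\det\bigl[\sigma_m(s^kQ(s/3))\bigr]=H[w_j]\,\det[(im)^k]\prod_{m\in J}Q(im/3).
\end{equation}

\emph{Step 3: comparison of the determinants.} Fix $0\le k<j$. The function $\psi(s)=s^k/Q(s/3)$ is analytic for $|\Im s|<3(j+1)$, and decays exponentially there. Let $q^0$ be the polynomial of degree less than $j$ that agrees with $\psi$ at the zeros of $\Pi$, and let $\chi=(\psi-q^0)/\Pi$. This function does not depend on $L$, and Lemma~\ref{lem:approx} applies to it with $w=w_j$ and $d=3(j+1)$. Put $q=q^0+\Pi\,S_L\chi$, a polynomial of degree less than $L+j$. Then
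\[
s^k-q(s)Q(s/3)=\Pi(s)\,Q(s/3)\,(\chi-S_L\chi)(s).
\]
Each $\delta_m$ annihilates the right side. So does each $I_l$, since after moving the contour its value is $3^j\int_\RR s^l(\chi-S_L\chi)w_j\,ds=0$.

Let $q_k$ be the remainder of $q$ on division by $\Pi(s/3)$. The quotient has degree less than $L$, so \eqref{eq:orth} yields
\[
\sigma_m(s^k)=\sigma_m\bigl(q(s)Q(s/3)\bigr)=\sigma_m\bigl(q_k(s)Q(s/3)\bigr),\qquad m\in J.
\]
The zeros of $\Pi(s/3)$ are the points $3im$, $m\in J$, which lie in the strip of Lemma~\ref{lem:approx}. Hence, as $L\to\infty$,
\[
q_k(3im)=q(3im)\to\psi(3im)=\frac{(3im)^k}{Q(im)}.
\]
The polynomials $q_0,\dots,q_{j-1}$ have degree less than $j$. If $Y_L$ is the determinant of their matrix of coefficients, then
\[
\det[\sigma_m(s^k)]=Y_L\det\bigl[\sigma_m(s^kQ(s/3))\bigr],\qquad
Y_L=\frac{\det[q_k(3im)]}{\det[(3im)^k]}\to\prod_{m\in J}\frac1{Q(im)}.
\]
Combine this with \eqref{eq:Ej}, \eqref{eq:two} and part (a).
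\end{proof}

\subsection{Proof of Proposition~\ref{prop:asym}}

We use the following estimate of Szeg\H o type, also proved in Section~\ref{sec:op}.

\begin{lemma}\label{lem:szego}
Let $h:\RR\to\CC$ be continuously differentiable, with $\Re h>0$, and suppose that $h-1$ and $h'$ are $O(s^{-2})$ at infinity. Then
\[
|H[hw_*]|\asymp H[w_*]\,L^{\lambda(h)},\qquad\text{where }\lambda(h)=\frac1{3\pi}\int_\RR\log|h(s)|\,ds.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:asym}]
The weight defining $D(\phi)$ has different limiting phases at $\pm\infty$, and we remove these by shifting the contour to $\RR+3i\phi/(2\pi)$. No pole is crossed, since $\phi<2\pi/3$. With $\tau=3\phi/4\in[0,\pi/2)$, the result is $D(\phi)=H[h_\tau w_*]$, where
\[
h_\tau(s)=2\cosh(\pi s/3)\,\frac{\cosh(\pi s/6+i\tau)}{\cosh(\pi s/2+i\tau)}.
\]
Both $h_\tau-1$ and $h_\tau'$ decay exponentially. The arguments of the numerator and denominator both lie between $0$ and $\tau\operatorname{sgn}s$, whence $\Re h_\tau>0$. So Lemma~\ref{lem:szego} applies.

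For $y>0$ and $0\le\tau\le\pi/2$, expansion of the logarithm gives
\[
\int_\RR\bigl(\log|2\cosh(ys+i\tau)|-y|s|\bigr)\,ds
=\frac1y\sum_{n\ge1}\frac{(-1)^{n-1}\cos2n\tau}{n^2}=\frac1y\Bigl(\frac{\pi^2}{12}-\tau^2\Bigr).
\]
Consequently,
\begin{equation}\label{eq:lambda}
\lambda(h_\tau)=\frac1{3\pi}\Bigl[\frac3\pi\cdot\frac{\pi^2}{12}+\Bigl(\frac6\pi-\frac2\pi\Bigr)\Bigl(\frac{\pi^2}{12}-\tau^2\Bigr)\Bigr]=\frac7{36}-\frac{4\tau^2}{3\pi^2},
\end{equation}
which proves the first claim.

By \eqref{eq:wj}, $w_j/w_*$ is the product of the factors $(s^2+m^2)/(s^2+9m^2)$ with $h_0$ if $j$ is even, and with $h_{\pi/2}$ if $j$ is odd. It is smooth and positive, and satisfies the conditions of Lemma~\ref{lem:szego}. The logarithm of the factor indexed by $m>0$ has integral $-4\pi m$, and the positive members of $J$ have sum $\lfloor j^2/4\rfloor$. By \eqref{eq:lambda},
\[
\lambda(w_j/w_*)=\frac7{36}-\frac13\,1_{\{j\text{ odd}\}}-\frac43\Bigl\lfloor\frac{j^2}4\Bigr\rfloor=\frac7{36}-\frac{j^2}3.\qedhere
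\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:plane}}\label{sec:sep}

We recall Kesten's separation theorem (\cite{Kes}, \cite[Theorem~11]{Nol}), in the form stated as \cite[Theorem~3.5]{GM2}. Fix a small $\eps>0$, and fix $2j$ intervals of $\partial B_1$ of length $\eps$, with alternating colours, at distance more than $2\sqrt\eps$ from each other and from the corners. An arm ending at $(n,y)$ is \emph{fenced} there if it is joined, within distance $\sqrt\eps\,n$ of that point, to a vertical crossing of $[n,(1+\sqrt\eps)n]\times[y-\eps n,y+\eps n]$ of its own colour. Fences on the other sides, and at the interior boundary, are defined likewise. Let $A^{\mathrm{sep}}$ be the event that, for each of the intervals $I$, an arm of the colour of $I$ joins $NI$ to $nI$ and is fenced at both ends. The theorem states that $\PP(A^{\mathrm{sep}})\ge c\,\pi_{2j}(N,n)$ for $N$ large and $n\ge2N$.

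Fenced arms may be prolonged by the generalized FKG inequality \cite[Lemma~13]{Nol}. Suppose that we prescribe open paths in some corridors outside the annulus, and open$^*$ paths in others, where the corridors and fences of one colour use different edges from those of the other. Then conditioning on $A^{\mathrm{sep}}$ does not decrease the probability that all these paths exist.

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
Let $L=8n$, so that the configuration in $B_{2n}$ has the same law on the cylinder as in the plane.

We have $K=0$ if and only if $C_0$ contains a non-contractible circuit, and this implies $A_1(N,n)$. Conversely, $K=0$ if the following all occur: $A_1(N,n)$; every edge meeting $B_N$ is open; there is an open circuit surrounding the origin in $B_n\setminus B_{n/2}$; and there is an open non-contractible circuit between heights $-n/2$ and $n/2$. The first claim follows by the FKG inequality and the box-crossing property.

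On $E_j$, every arc leaves $B_{2n}$. Thus $2j$ disjoint pieces of interface run from the legs of $S$ to $\partial B_{2n}$. Each has an open path along one side and an open$^*$ path along the other. The $2j$ sectors between them therefore contain arms of alternating colours, and $\PP_L(E_j)\le\pi_{2j}(N,n)$ for large $N$.

For the reverse bound, choose the intervals as follows: $I_0$ on the bottom of $B_1$, $I_j$ on the top, $I_1^+,\dots,I_{j-1}^+$ in ascending order on the right side, and their mirror images $I_k^-$ on the left side. Give the intervals with index $k$ the colour of the vertex $(0,k)$. These colours alternate round $\partial B_1$. We prolong the arms of $A^{\mathrm{sep}}$ in three ways.
\begin{enumerate}
\item[(i)] For $0<k<j$, join the arms ending in $nI_k^+$ and $nI_k^-$ by a crossing of the horizontal corridor that runs between these intervals round the back of the cylinder.
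\item[(ii)] Join the arm ending in $nI_j$, through a vertical corridor, to a non-contractible circuit between heights $2n$ and $3n$. Do the same below for $nI_0$.
\item[(iii)] Inside $B_N$, join each $(0,k)$ to the interior fences with index $k$, along fixed disjoint lattice paths. Such paths exist when $N$ is large: they leave the vertices $(0,k)$ along the parallel lines of slope $1$, and then fan out to meet the appropriate intervals of $\partial B_N$ at right angles.
\end{enumerate}
The paths in (i) and (ii) exist with probability bounded away from $0$, by the box-crossing property. The cost of (iii) depends only on $N$. The whole construction therefore has probability at least $c\,\pi_{2j}(N,n)$.

It produces non-contractible circuits $\Gamma_0,\dots,\Gamma_j$, of alternating colours and in ascending order, with $\Gamma_k$ in the cluster of $(0,k)$. These $j+1$ clusters are distinct, since any two of the same colour are separated by a circuit of the other. The loop through $(0,k-\frac12)$ has the cluster of $(0,k-1)$ along one side and that of $(0,k)$ along the other. The $j$ loops obtained for $k=1,\dots,j$ are therefore distinct. None is contractible, since otherwise one of the clusters would lie in a disc. Each arc of $S$ is thus an entire non-contractible loop, and $E_j$ occurs.
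\end{proof}

\subsection{Orthogonal polynomials}\label{sec:op}

It remains to prove Lemmas~\ref{lem:approx} and~\ref{lem:szego}. We pass to the variable $x=2s/3$, in which $w_*\,ds$ is proportional to the probability measure $\mu(dx)=dx/(2\cosh(\pi x/2))$. The associated Meixner--Pollaczek polynomials $p_n$ are given by
\begin{equation}\label{eq:gen}
G(z,x)=\sum_{n\ge0}p_n(x)z^n=\frac{e^{x\arctan z}}{\sqrt{1+z^2}}=(1+iz)^{-(1+ix)/2}(1-iz)^{-(1-ix)/2}.
\end{equation}
By \eqref{eq:sec}, for real $t$ and small $z,z'$,
\begin{equation}\label{eq:gen2}
\int e^{itx}G(z,x)G(z',x)\,d\mu=\frac1{(1-zz')\cosh t-i(z+z')\sinh t}.
\end{equation}
The case $t=0$ shows that the $p_n$ are orthonormal. The case $z'=0$ gives
\begin{equation}\label{eq:coef}
\int e^{itx}p_n\,d\mu=\frac{(i\tanh t)^n}{\cosh t}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Let $d$ now denote the half-width of the strip in the variable $x$, and let $0<d_1<d_2<d$. By the Paley--Wiener theorem, $\chi(x)=\int\hat\chi(t)e^{itx}\,dt$ with $\int|\hat\chi(t)|e^{d_2|t|}\,dt<\infty$. By \eqref{eq:coef}, the distance in $L^2(\mu)$ from $e^{itx}$ to the polynomials of degree less than $n$ is
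\[
|\tanh t|^n\le\exp(-ne^{-2|t|})\le Cn^{-d_2/2}e^{d_2|t|}.
\]
The norms of $L^2(w)$ and $L^2(\mu)$ are equivalent, and $S_n\chi$ is the best approximation in the former. Hence $\|\chi-S_n\chi\|_{L^2(\mu)}\le Cn^{-d_2/2}$.

Let $x$ range over a compact subset of $\{|\Im x|\le d_1\}$. By \eqref{eq:gen}, $|G(z,x)|^2\le C|1+z^2|^{-1-d_1}$ for $|z|<1$. Parseval's identity on the circle $|z|=1-1/n$ gives $\sum_{k<2n}|p_k(x)|^2\le Cn^{d_1}$. By the Cauchy--Schwarz inequality,
\[
|S_{2n}\chi(x)-S_n\chi(x)|\le Cn^{(d_1-d_2)/2}.
\]
For each $n$, the sequence $(S_{2^rn}\chi)_{r\ge0}$ thus converges locally uniformly in $|\Im x|<d_1$. Its limit is analytic and equals $\chi$ on $\RR$, so it is $\chi$. Summing the last bound over these scales gives $|\chi(x)-S_n\chi(x)|\le Cn^{(d_1-d_2)/2}\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:szego}]
We follow the classical scheme for Toeplitz determinants with sectorial symbols. Let $\sP$ be the orthogonal projection of $L^2(\mu)$ onto the polynomials of degree less than $L$. Identify a bounded function $g$ with the operator of multiplication by $g$, and let $T(g)=\sP g\sP$, acting on the range of $\sP$. Then $H[hw_*]/H[w_*]=\det T(h)$, and we must show that
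\begin{equation}\label{eq:goal}
\log|\det T(h)|=\frac{\log L}{2\pi}\int_\RR\log|h|\,dx+O(1).
\end{equation}

The leading coefficient of $p_n$ is $1/n!$, so the Christoffel--Darboux formula reads
\begin{equation}\label{eq:CD}
\sum_{k<n}p_k(x)p_k(y)=n\,\frac{p_n(x)p_{n-1}(y)-p_{n-1}(x)p_n(y)}{x-y}.
\end{equation}
By \eqref{eq:gen}, $p_k(i)=i^k$. Setting $y=i$ and taking the squared norm of each side, we find
\begin{equation}\label{eq:one}
\int\frac{p_n(x)^2+p_{n-1}(x)^2}{1+x^2}\,d\mu=\frac1n.
\end{equation}

\emph{Step 1: traces.} We claim that, for continuous $g$ with $g=O(x^{-2})$,
\begin{equation}\label{eq:trace}
\tr T(g)=\frac{\log L}{2\pi}\int_\RR g\,dx+O(1).
\end{equation}
For $g=1/(1+x^2)$, this follows on summing \eqref{eq:one} over odd $n<L$. By subtracting a multiple of that function, we may assume that $\int g\,dx=0$. The Fourier transform of $g$ then satisfies $|\hat g(t)|\le C|t|^{1/2}$.

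Put $z=\sqrt y\,e^{i\varphi}$ and $z'=\sqrt y\,e^{-i\varphi}$ in \eqref{eq:gen2}, and average over $\varphi$. This gives
\[
\sum_ny^n\int e^{itx}p_n^2\,d\mu=\frac1{\cosh t}\bigl(1-2y(1-2y_0)+y^2\bigr)^{-1/2},\qquad y_0=\tanh^2t.
\]
Thus $\int e^{itx}p_n^2\,d\mu=P_n(1-2y_0)/\cosh t$, where $P_n$ is the Legendre polynomial. For $t\ne0$, the Dirichlet--Mehler formula \cite[Section~4.8]{Sze} may be written as
\[
P_n(1-2y_0)=\frac1\pi\int_{y_0}^1\frac{\sin\bigl((2n+1)\arcsin\sqrt y\bigr)}{\sqrt{y(1-y)(y-y_0)}}\,dy.
\]
The sum over $n<L$ of the numerators is $\sin^2(L\arcsin\sqrt y)/\sqrt y$. Hence
\[
0\le\sum_{n<L}\int e^{itx}p_n^2\,d\mu\le\frac1{\pi\cosh t}\int_{y_0}^1\frac{dy}{y\sqrt{(1-y)(y-y_0)}}=\frac1{\sinh|t|}.
\]
By Parseval's identity, $|\tr T(g)|\le C\int|t|^{1/2}/\sinh|t|\,dt<\infty$, which proves \eqref{eq:trace}.

\emph{Step 2: commutators.} Suppose that $|g'(x)|\le c_1/(1+x^2)$, and that $g$ has equal limits at $\pm\infty$. Then $g\circ\tan$ is Lipschitz and $\pi$-periodic, so that
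\[
|g(x)-g(y)|\le\frac{c_2|x-y|}{\sqrt{(1+x^2)(1+y^2)}},\qquad c_2=\frac{\pi c_1}2.
\]
The operator $g\sP-\sP g$ has kernel $(g(x)-g(y))\sum_{k<L}p_k(x)p_k(y)$. By \eqref{eq:CD}, the Cauchy--Schwarz inequality and \eqref{eq:one}, its Hilbert--Schmidt norm satisfies
\begin{equation}\label{eq:HS}
\|g\sP-\sP g\|_2\le c_2L\int\frac{p_L^2+p_{L-1}^2}{1+x^2}\,d\mu=c_2.
\end{equation}
The same bound holds for $\sP g(1-\sP)$ and $(1-\sP)g\sP$.

\emph{Step 3: interpolation.} For $0\le t\le1$, let $h^t=1+t(h-1)$ and $g^t=(h-1)/h^t$, where $t$ is a superscript. There exists $c>0$ such that $\Re h^t\ge c$ for all $t$. Therefore $T(h^t)$ is invertible, with $\|T(h^t)^{-1}\|\le1/c$. Since $T(h-1)=T(h^t)T(g^t)+\sP h^t(1-\sP)g^t\sP$,
\[
\frac d{dt}\log\det T(h^t)=\tr\bigl[T(h^t)^{-1}T(h-1)\bigr]
=\tr T(g^t)+\tr\bigl[T(h^t)^{-1}\sP h^t(1-\sP)g^t\sP\bigr].
\]
Step 2 applies to $h^t$ and $g^t$ with a constant independent of $t$. By \eqref{eq:HS}, the last trace is bounded uniformly in $t$ and $L$. As $\int_0^1g^t\,dt=\log h$, integration over $t$ gives $\log|\det T(h)|=\tr T(\log|h|)+O(1)$. Now \eqref{eq:goal} follows from \eqref{eq:trace}.
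\end{proof}

\end{document}
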